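\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Klog}{K^{\log}}

\begin{document}

\title{K-Semistability and Singularities that are not $\QQ$-Gorenstein}
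\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the $\QQ$-Gorenstein hypothesis from Odaka's theorem on the singularities of normal K-semistable varieties. We prove that on any such variety all pluricanonical forms extend to a resolution with logarithmic poles. Consequently the canonical algebra is finitely generated and defines a small log canonical modification. The same holds for normal isolated singularities that are semistable in the sense of Mumford. In the other direction we give, in every dimension at least four, a normal K-semistable variety that is not log canonical in the sense of de Fernex and Hacon.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Mumford \cite{Mum} it has been understood that stability of a projective variety restricts its singularities. The central result of this kind is due to Odaka \cite{Od}: if a normal polarised variety $(X,L)$ is K-semistable, and if $K_X$ is $\QQ$-Cartier, then $X$ is log canonical. A version for pairs is proved by Boucksom--Hisamoto--Jonsson \cite{BHJ}, and a version for local rings by Ma--Smirnov \cite{MS}, again under hypotheses of $\QQ$-Gorenstein type.

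The definitions of K-stability and of Chow stability make no reference to such a hypothesis, and there is no reason for a limit in the Hilbert scheme to satisfy it. So one would like to know what becomes of Odaka's theorem for an arbitrary normal variety. Our main result is the following answer.

\begin{thm}\label{thm:main}
Let $(X,L)$ be a normal polarised variety that is K-semistable.
\begin{enumerate}
\item If $\pi\colon Y\to X$ is a resolution with reduced exceptional divisor $E$, then
\[\pi_*\cO_Y(m(K_Y+E))=\cO_X(mK_X)\quad\text{for all }m\ge1.\]
\item The $\cO_X$-algebra $\bigoplus_{m\ge0}\cO_X(mK_X)$ is finitely generated. Its relative $\Proj$ is log canonical, and is isomorphic to $X$ in codimension one.
\end{enumerate}
\end{thm}

When $K_X$ is $\QQ$-Cartier each statement says that $X$ is log canonical. In general the first says that $X$ is \emph{pseudo-lc} in the sense of Hashizume \cite{Has}, and the second then follows from his work. The theorem applies in particular to normal varieties that are asymptotically Chow or Hilbert semistable, since these are K-semistable \cite{RT}.

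The more familiar extension of log canonicity to normal varieties is that of de Fernex--Hacon \cite{dFH}, which asks for an effective $\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is a log canonical pair. It is natural to expect K-semistability to imply this stronger property, but it does not.

\begin{thm}\label{thm:example}
For every $n\ge4$ there is a normal K-semistable polarised variety $(X,L)$ of dimension $n$ such that $(X,\Delta)$ is not a log canonical pair for any effective $\QQ$-divisor $\Delta$.
\end{thm}

The proof of Theorem \ref{thm:main} also has a local form. Following Mumford, call a point $o$ of an $n$-dimensional variety $X$ \emph{semistable} if
\begin{equation}\label{eq:mumford}
e(I)\le (n+1)!\,\operatorname{length}\big(\cO_{X,o}[[\tau]]/I\big)
\end{equation}
for every ideal $I\subset\cO_{X,o}[[\tau]]$ of finite colength, where $e(I)$ is the multiplicity.

\begin{thm}\label{thm:local}
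Both conclusions of Theorem \ref{thm:main} hold near any normal isolated singularity that is semistable.
\end{thm}

Odaka destabilises a variety by blowing up an ideal that comes from its log canonical modification \cite{OX}. The ideal exists because the discrepancy divisor on this modification is both exceptional and relatively ample. When $K_X$ is not $\QQ$-Cartier there is no such divisor. We work instead with a single exceptional divisor along which some pluricanonical form has a bad pole. The filtration that it defines need not be finitely generated, and most of the paper is spent showing that K-semistability nevertheless imposes on it the slope inequality of Ross--Thomas \cite{RT}, written in terms of volumes (Theorem \ref{thm:slope}).

In the $\QQ$-Gorenstein setting, invariants of this kind have been studied by Dervan--Legendre \cite{DL}, Boucksom--Jonsson \cite{BJ} and Li \cite{Li}. The idea of comparing them with test configurations through Fujita approximations that control the relative canonical class is Li's. An approximation theorem of that type has recently been proved by Trusiani (see the account in \cite{Pap}). We need one that leaves an arbitrarily bad singular locus untouched, and we prove it in full.

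For surfaces a small modification is an isomorphism, so the two theorems above leave one dimension undecided.

\begin{question}
Is there a normal K-semistable threefold that is not log canonical in the sense of de Fernex--Hacon?
\end{question}

Section \ref{sec:prelim} recalls what we need about K-stability and volumes. In Section \ref{sec:forms} we state the slope inequality and deduce Theorem \ref{thm:main} from it. The approximation result is in Section \ref{sec:approx}, and is used in Section \ref{sec:slope} to prove the slope inequality. Theorems \ref{thm:local} and \ref{thm:example} are proved in Sections \ref{sec:local} and \ref{sec:example}.

\subsection*{Terminology}
Varieties are irreducible and defined over $\CC$. A \emph{polarised variety} $(X,L)$ is a projective variety of dimension $n\ge 2$ with an ample $\QQ$-Cartier divisor. When $X$ is normal $K_X$ is a Weil divisor, and so can be intersected with $\QQ$-Cartier divisors. We set
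\[V=L^n\quad\text{and}\quad \sigma=\frac{K_X.L^{n-1}}{L^n}.\]
A $\QQ$-Cartier divisor and its pullbacks are often denoted by the same letter.

A resolution $\pi\colon Y\to X$ is \emph{adapted} if it is the blowup of an ideal $\mathfrak g$ whose zero set has codimension at least two. Then $\mathfrak g\cdot\cO_Y=\cO_Y(-G)$, where $G=\sum g_iE_i$ has the same support as the reduced exceptional divisor $E=\sum E_i$. A composition of blowups with centres lying over a closed set is the blowup of one ideal whose zeros lie in that set. So by Hironaka's theorem any exceptional prime divisor over $X$ appears on an adapted resolution.

\section{K-stability and volumes}\label{sec:prelim}

We refer to \cite{BHJ} for the first part of this section and to \cite{BFJ} for the second.

Let $(X,L)$ be a normal polarised variety. By a \emph{test configuration} we mean a normal projective variety $\cX$ with a $\CC^*$-equivariant morphism to $\PP^1$ and a relatively ample linearised $\QQ$-line bundle $\cL$, together with an equivariant isomorphism with $(X,L)\times(\PP^1\setminus 0)$ away from the central fibre $\cX_0$. With a suitable normalisation, its Donaldson--Futaki invariant is given by
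\begin{equation}\label{eq:DF}
V\cdot\DF(\cX,\cL)=K_{\cX/\PP^1}.\cL^n-\frac{n\sigma}{n+1}\,\cL^{n+1}.
\end{equation}
This formula requires only normality \cite[Prop.\ 3.34]{BHJ}.

\begin{defn}
The pair $(X,L)$ is \emph{K-semistable} if $\DF(\cX,\cL)\ge0$ for every test configuration.
\end{defn}

Allowing $\cX$ to be non-normal gives the same notion \cite[Prop.\ 3.15]{BHJ}. Put
\[\Klog_{\cX}=K_{\cX/\PP^1}+(\cX_0)_{\mathrm{red}}-\cX_0.\]
Let $\tau$ be the coordinate on $\PP^1$, and let $\cX'$ be the normalised base change of $\cX$ under $\tau\mapsto\tau^d$. By the ramification formula $\Klog_{\cX'}$ is the pullback of $\Klog_{\cX}$. If $d$ is sufficiently divisible then $\cX'_0$ is reduced, so $\Klog_{\cX'}=K_{\cX'/\PP^1}$. Hence if $(X,L)$ is K-semistable, every test configuration satisfies
\begin{equation}\label{eq:M}
\Klog_{\cX}.\cL^n\ge\frac{n\sigma}{n+1}\,\cL^{n+1}.
\end{equation}

Now let $W$ be a smooth projective variety of dimension $N$. By \cite[Thm.\ A]{BFJ} the volume is a $C^1$ function on the big cone, and
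\begin{equation}\label{eq:derivative}
\frac{d}{dt}\Big|_{t=0}\vol(D+t\xi)=N\,\xi.\langle D^{N-1}\rangle.
\end{equation}
Here the curve class $\langle D^{N-1}\rangle$ is the \emph{positive intersection product}, which equals $D^{N-1}$ when $D$ is nef. Its degree on an effective divisor is non-negative, and $D.\langle D^{N-1}\rangle=\vol(D)$. Its degree on a nef divisor does not decrease when an effective divisor is added to $D$.

\begin{lem}\label{lem:convergence}
Let $D_j\to D$ be big classes on $W$, and let $Q_j$ be nef $\QQ$-Cartier divisors on birational models $W_j\to W$ such that $D_j-Q_j$ is effective. If $Q_j^N\to\vol(D)$, then $\xi.Q_j^{N-1}\to\xi.\langle D^{N-1}\rangle$ for every divisor $\xi$ on $W$.
\end{lem}

\begin{proof}
All the $Q_j$ are bounded above by one ample class on $W$. So by \cite[Cor.\ 3.4]{BFJ} there is a constant $C$, independent of $j$, such that for $|t|\le1$
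\[\vol(D_j+t\xi)\ge\vol(Q_j+t\xi)\ge Q_j^N+Nt\,\xi.Q_j^{N-1}-Ct^2.\]
Let $j\to\infty$, then let $t\to0$ from each side and use \eqref{eq:derivative}.
\end{proof}

\section{Poles of pluricanonical forms}\label{sec:forms}

The following is the only consequence of K-semistability that we use. It is proved in Section \ref{sec:slope}.

\begin{thm}\label{thm:slope}
Let $(X,L)$ be normal and K-semistable, and let $E_0$ be an exceptional prime divisor on an adapted resolution $Y$. If $s>0$ and $L-sE_0$ is big, then
\[\int_0^s (K_Y+E).\langle(L-xE_0)^{n-1}\rangle\,dx\ \ge\ \sigma\int_0^s\vol(L-xE_0)\,dx.\]
\end{thm}

\begin{example}
Let $Y$ be the blowup of a smooth surface at a point, and let $s$ be less than the Seshadri constant. The inequality reads $\int_0^s(2x+\sigma x^2)\,dx\ge0$, that is $-\sigma\le 3/s$. This is the slope inequality of \cite{RT} for a reduced point.
\end{example}

We compare Theorem \ref{thm:slope} with an estimate in the opposite direction.

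\begin{prop}\label{prop:pole}
Let $(X,L)$ be a normal polarised variety for which statement (1) of Theorem \ref{thm:main} fails. Then there are an adapted resolution $Y$, an exceptional prime divisor $E_0\subset Y$ and constants $a>0$ and $b\ge0$ with the following property. For all small $s>0$ the function $u(x)=V-\vol(L-xE_0)$ satisfies $u(s)>0$ and
\[\int_0^s (K_Y+E).\langle(L-xE_0)^{n-1}\rangle\,dx\ \le\ \sigma Vs+\Big(bs-\frac an\Big)u(s).\]
Moreover $Y\to X$ can be taken to be an isomorphism over the smooth locus.
\end{prop}

\begin{proof}
By assumption some local section of $\cO_X(mK_X)$, regarded as a rational pluricanonical form, has a pole of order greater than $m$ along an exceptional prime divisor $E_0$ over $X$. The centre of $E_0$ must lie in the singular locus.

Choose $b\ge 0$ such that $bL$ is Cartier and $\cO_X(m(K_X+bL))$ is globally generated. This sheaf is invertible on the smooth locus. So there is an adapted resolution $Y$, an isomorphism over that locus, on which $E_0$ appears and on which the pullback of the sheaf modulo torsion is invertible. Write this line bundle as $\cO_Y(mM)$. Then $M$ is nef and
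\[K_Y+E=M-bL+\sum a_iE_i,\]
where $m(a_i-1)$ is the least order along $E_i$ of a local section of $\cO_X(mK_X)$. In particular $a:=-a_0$ is positive.

Write $\gamma_x=\langle(L-xE_0)^{n-1}\rangle$ for small $x\ge0$. By \eqref{eq:derivative} we have $E_0.\gamma_x=u'(x)/n$. If $i\ne0$ and $t\ge0$ then $\vol(L-xE_0+tE_i)=\vol(L-xE_0)$, because $X$ is normal and $E_i$ is exceptional. Hence $E_i.\gamma_x=0$. Furthermore
\[M.\gamma_x\le M.L^{n-1}=(\sigma+b)V\quad\text{and}\quad L.\gamma_x\ge(L-xE_0).\gamma_x=V-u(x).\]
Putting these together,
\[(K_Y+E).\gamma_x\le\sigma V+b\,u(x)-\frac an\,u'(x).\]
Since $u$ is non-decreasing and $u(0)=0$, integration gives the stated bound. Finally $u(s)>0$, because subtracting a non-zero effective divisor from a nef and big divisor strictly lowers its volume \cite[Thm.\ A]{FKL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that (1) fails, and take $Y$ and $E_0$ from Proposition \ref{prop:pole}. The right hand side in Theorem \ref{thm:slope} is at least $\sigma Vs-|\sigma|s\,u(s)$. Therefore
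\[0\le\Big((b+|\sigma|)s-\frac an\Big)u(s)\]
for all small $s>0$, which is absurd. This proves (1).

For (2), recall from \cite[Sec.\ 4]{Has} that $X$ is pseudo-lc precisely when the following holds: for every affine open $U\subset X$ and every effective $\mathbb R$-divisor $B$ with $K_U-B$ being $\mathbb R$-Cartier, all discrepancies of $(U,-B)$ are at least $-1$. It is enough to check this for rational $B$, since the admissible $B$ supported on a given divisor form a rational polyhedron on which each discrepancy is affine. For rational $B$ and suitable $m$, the divisor $mB$ is locally the divisor of a section $\theta$ of $\cO_X(mK_X)$. The discrepancy along a prime divisor $F$ over $U$ is then $\ord_F(\theta)/m$, which is at least $-1$ by (1).

Thus $X$ is pseudo-lc. Hashizume's theorem \cite[Thm.\ 1.1]{Has} states that for such a variety there is a small projective birational morphism $h\colon X'\to X$ with $X'$ log canonical and $K_{X'}$ relatively ample. As $h$ is small we have $h_*\cO_{X'}(mK_{X'})=\cO_X(mK_X)$, and (2) follows.
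\end{proof}

\section{Approximation of big divisors}\label{sec:approx}

In this section $\cX$ is any normal projective variety of dimension $N$ with a $\CC^*$-action. Fix an ample divisor $H$ on $\cX$, and a resolution $p\colon W\to\cX$ that is the blowup of an ideal whose zeros lie in the singular locus. If a birational morphism $\mu\colon\cX'\to\cX$ is an isomorphism over a neighbourhood of the singular locus, then $\mu^*$ is defined on all Weil divisors. In that case $K_{\cX'/\cX}=K_{\cX'}-\mu^*K_{\cX}$ is effective.

\begin{prop}\label{prop:approx}
Let $D$ be an invariant big $\QQ$-Cartier divisor on $\cX$. Suppose that its stable base locus $Z$ has codimension at least two and lies in the smooth locus. Then there is a rational $\alpha\ge1$ with the following property. For every rational $\varepsilon>0$ there are a normal variety $\cX_\varepsilon$, an equivariant birational morphism $\mu\colon\cX_\varepsilon\to\cX$ that is an isomorphism away from $Z$, and an ample divisor
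\[P_\varepsilon=\mu^*(D+\varepsilon\alpha H)-R_\varepsilon\]
with $R_\varepsilon$ effective and exceptional, such that as $\varepsilon\to0$
\begin{enumerate}
\item $P_\varepsilon^N\to\vol(D)$,
\item $\mu^*(p_*\xi).P_\varepsilon^{N-1}\to\xi.\langle (p^*D)^{N-1}\rangle$ for every divisor $\xi$ on $W$, and
\item $K_{\cX_\varepsilon/\cX}.P_\varepsilon^{N-1}\to0$.
\end{enumerate}
\end{prop}

The first two properties hold for ordinary Fujita approximations. To obtain the third we add a small multiple of the relative canonical class and pass to the relative ample model.

\begin{proof}
We identify $Z$ with its preimage in $W$. Choose an ample Cartier divisor $A_0$ on $W$ that is a multiple of $H$ minus an effective $p$-exceptional divisor. Let
\[A=\alpha H-J\]
be a multiple of $A_0$, so large that $\alpha\ge1$ and $A-K_W-H-2NA_0$ is nef. Here $J$ is effective and disjoint from $Z$.

\medskip\noindent\emph{Step 1: Construction.}
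For $k$ sufficiently divisible, let $W'\to W$ be the functorial log resolution of the base ideal of $|kD|$. It is an isomorphism away from $Z$ and is equivariant over the smooth locus of $\cX$. On $W'$ write $D=Q+R$, where $|kQ|$ is free and $kR$ is the fixed divisor. A general divisor $\Theta\sim_{\QQ}Q/\varepsilon$ with small coefficients makes $(W',\Theta)$ a klt pair. By \cite[Thm.\ 1.2]{BCHM} this pair has a log canonical model $(W^+,\Theta^+)$ over $W$. Thus $W'\dashrightarrow W^+$ is a birational contraction, $(W^+,\Theta^+)$ is klt, and $K_{W^+}+\Theta^+$ is ample over $W$. The morphism $W^+\to W$ is an isomorphism away from $Z$.

Let $R_\varepsilon$ be the pushforward of $R-\varepsilon K_{W'/W}$ to $W^+$, and put $Q^+=D+\varepsilon A-R_\varepsilon$. Then
\begin{equation}\label{eq:adjoint}
Q^+\sim_{\QQ}\varepsilon\big(K_{W^+}+\Theta^++(A-K_W)\big).
\end{equation}
So $-R_\varepsilon$ is $\QQ$-Cartier and ample over $W$. As it is also exceptional over $W$, the negativity lemma \cite[Lem.\ 3.39]{KM} shows that $R_\varepsilon$ is effective.

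Define $\cX_\varepsilon$ by gluing $\cX\setminus Z$ to the part of $W^+$ that lies over the smooth locus of $\cX$. Over that locus it is the relative $\Proj$ of the section algebra of the invariant divisor $\varepsilon K_{W'/W}-R$, so the action lifts. The pullback of $P_\varepsilon$ to $W^+$ is $Q^++\varepsilon J$.

\medskip\noindent\emph{Step 2: Ampleness.}
By the cone theorem \cite[Thm.\ 3.7]{KM}, every $(K_{W^+}+\Theta^+)$-negative extremal ray is spanned by a curve on which this divisor has degree at least $-2N$. Such a curve is not contracted in $W$, so $K_{W^+}+\Theta^++2NA_0$ is nef. By \eqref{eq:adjoint} and the choice of $A$, the divisor $Q^+-\varepsilon H$ is nef.

Consequently $Q^+-\varepsilon H+\varepsilon J$ has non-negative degree on curves not contained in $J$. A curve contained in $J$ misses the preimage of $Z$. On such a curve this divisor agrees with $D+\varepsilon(\alpha-1)H$, and again has non-negative degree. So $P_\varepsilon-\varepsilon H$ is nef. Since $P_\varepsilon+tH$ is ample for large $t$, it follows that $P_\varepsilon$ is ample.

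\medskip\noindent\emph{Step 3: Estimates.}
On a common resolution of $W'$ and $W^+$ consider $\Xi=Q^+-(Q+\varepsilon A)$. Its pushforward to $W^+$ is the effective divisor $\varepsilon K_{W^+/W}$, and $-\Xi$ is nef over $W^+$. By the negativity lemma $\Xi$ is effective. As $Q^+$ and $Q+\varepsilon A$ are nef,
\[(Q^+)^N-(Q+\varepsilon A)^N=\sum_{i=0}^{N-1}\Xi.(Q^+)^i.(Q+\varepsilon A)^{N-1-i}\ \ge\ \varepsilon K_{W^+/W}.(Q^+)^{N-1}.\]
On the other hand $(Q^+)^N\le\vol(D+\varepsilon A)$, since $R_\varepsilon$ is effective. Because $J$ is disjoint from $K_{W^+/W}$, we obtain
\begin{equation}\label{eq:entropy}
0\le\varepsilon K_{\cX_\varepsilon/\cX}.P_\varepsilon^{N-1}\le\vol(D+\varepsilon A)-Q^N-N\varepsilon A.Q^{N-1}.
\end{equation}

As $k$ becomes large and divisible, $Q^N\to\vol(D)$ by Fujita's theorem \cite[Thm.\ 11.4.11]{Laz}. Hence $A.Q^{N-1}\to A.\langle D^{N-1}\rangle$ by Lemma \ref{lem:convergence}. Choose $k=k(\varepsilon)$ so that both errors are at most $\varepsilon^2$. By \eqref{eq:derivative} the right hand side of \eqref{eq:entropy} is then $o(\varepsilon)$, which proves (3). The inequalities
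\[Q^N\le(Q^+)^N\le P_\varepsilon^N\le\vol(D+\varepsilon\alpha H)\]
prove (1). Finally (2) follows from (1), Lemma \ref{lem:convergence} applied to $Q^++\varepsilon J$, and the projection formula.
\end{proof}

\section{The slope inequality}\label{sec:slope}

Fix a normal polarised variety $(X,L)$, an adapted resolution $\pi\colon Y\to X$ and an exceptional prime divisor $E_0\subset Y$. For an integer $r\ge1$ set
\[\Gamma=G+rE_0.\]
The term $G$ is there to separate the base locus from the singularities, and it will disappear when $r\to\infty$.

\begin{prop}\label{prop:configurations}
Let $c>0$ be a rational number such that $L-c\Gamma$ is big. Then there are test configurations $(\cX_\varepsilon,\cL_\varepsilon)$ for $(X,L)$ with
\begin{align*}
\lim_{\varepsilon\to0}\ \cL_\varepsilon^{n+1}&=(n+1)\int_0^c\vol(L-x\Gamma)\,dx,\\
\limsup_{\varepsilon\to0}\ \Klog_{\cX_\varepsilon}.\cL_\varepsilon^n&\le n\int_0^c(K_Y+E).\langle(L-x\Gamma)^{n-1}\rangle\,dx.
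\end{align*}
\end{prop}

We first check that this is enough.

\begin{proof}[Proof of Theorem \ref{thm:slope}]
We may assume that $s$ is rational. Put $\Gamma_r=E_0+G/r$ and $c=s/r$, so that $L-c\Gamma=L-s\Gamma_r$ is big for large $r$. By \eqref{eq:M}, Proposition \ref{prop:configurations} and a change of variable,
\[\int_0^s(K_Y+E).\langle(L-x\Gamma_r)^{n-1}\rangle\,dx\ \ge\ \sigma\int_0^s\vol(L-x\Gamma_r)\,dx.\]
Since the volume is $C^1$ on the big cone, we may let $r\to\infty$.
\end{proof}

To prove the Proposition we build a degeneration of $X$ in two steps. Let $\cX^1$ be the normalised blowup of $X\times\PP^1$ along the ideal $\mathfrak g+(\tau)$. Consider the open set, over $\tau\neq\infty$, on which the pullback of this ideal is generated by $\mathfrak g$. It is the total space of a line bundle over $Y$, with fibre coordinate $z=\tau/g$ for a local equation $g$ of $G$. In particular it is smooth. The part of the central fibre outside this open set is finite over the zero set of $\mathfrak g$, so contains no divisor.

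Now let $e$ be a local equation for $E_0$, and let $\cX\to\cX^1$ be the blowup of the ideal $(z,e^r)$. One chart is smooth, with fibre coordinate $z'=z/e^r$ over $Y$. The other is the normal hypersurface $zw=e^r$. So $\cX$ is normal, and its central fibre has the following components:
\begin{itemize}
\item the proper transform $Y_0=\{z'=0\}\simeq Y$ of $X\times0$, which lies in the smooth locus of $\cX$;
\item for each $i$ a divisor $\cE_i$ over $E_i$, along which $\tau$ has order $g_i$;
\item the exceptional divisor $\cE$ of the second blowup, along which $\tau$ has order $g_0+r$.
\end{itemize}
A rational function on $X$ has the same order along $\cE_i$ as along $E_i$, and the same order along $\cE$ as along $E_0$.

Given a $\QQ$-divisor $\Delta$ on $Y$ with coefficient $\delta_i$ along $E_i$, define
\[\Delta^\sharp=\overline{\pi_*\Delta\times\CC^*}+\sum_i\delta_i\cE_i+\delta_0\cE.\]
Then $L^\sharp$ is the pullback of $L$ to $\cX$. If $\theta$ is a rational $n$-form on $X$, then $\theta\wedge d\tau/\tau=\theta\wedge dz/z=\theta\wedge dz'/z'$. Taking the divisor of this form gives
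\begin{equation}\label{eq:Ksharp}
\Klog_{\cX}\sim(K_Y+E)^\sharp.
\end{equation}

\begin{lem}\label{lem:volume}
The divisor $D=L+cY_0$ on $\cX$ is big with
\[\vol(D)=(n+1)\int_0^c\vol(L-x\Gamma)\,dx.\]
Its stable base locus is contained in that of $L-c\Gamma$, regarded as a subset of $Y_0$. For $p\colon W\to\cX$ as in Section \ref{sec:approx} and any divisor $\Delta$ on $Y$, there is a divisor $\xi$ on $W$ with $p_*\xi=\Delta^\sharp$ and
\[\xi.\langle(p^*D)^n\rangle=n\int_0^c\Delta.\langle(L-x\Gamma)^{n-1}\rangle\,dx.\]
\end{lem}

\begin{proof}
Let $t\ge0$ be rational and $k$ sufficiently divisible. The divisor $k(D+t\Delta^\sharp)$ is invariant, so its space of sections is spanned by functions $f\tau^{-\lambda}$ with $f\in\CC(X)$. The conditions along $X\times\infty$ and $Y_0$ say that $0\le\lambda\le kc$. Given this, the condition along $\cE_0$ is implied by the one along $\cE$, and the remaining conditions say exactly that $f$ is a section of $k(L+t\Delta)-\lambda\Gamma$ on $Y$. Hence
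\begin{equation}\label{eq:sections}
H^0\big(\cX,k(D+t\Delta^\sharp)\big)=\bigoplus_{\lambda=0}^{kc}H^0\big(Y,k(L+t\Delta)-\lambda\Gamma\big).
\end{equation}
The dimensions of the summands are monotone in $\lambda$, so comparison with Riemann sums gives
\begin{equation}\label{eq:volumeintegral}
\vol(D+t\Delta^\sharp)=(n+1)\int_0^c\vol(L+t\Delta-x\Gamma)\,dx.
\end{equation}
Setting $t=0$ proves the first claim. For the second, the sections of $kD$ with $\lambda=0$ have no common zero outside $Y_0$, and those with $\lambda=kc$ restrict on $Y_0$ to the linear system $|k(L-c\Gamma)|$.

For the last claim choose a Cartier divisor $\Delta'\ge\Delta^\sharp$. Let $\xi$ be the proper transform of $\Delta^\sharp$ plus the exceptional part of $p^*\Delta'$. For $t\ge0$ the divisors $k(p^*D+t\xi)$ and $k(D+t\Delta^\sharp)$ have the same sections. Now differentiate \eqref{eq:volumeintegral} from the right at $t=0$, using \eqref{eq:derivative} on both $W$ and $Y$.
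\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:configurations}]
By Lemma \ref{lem:volume} the stable base locus $Z$ of $D$ is a proper closed subset of $Y_0$, so Proposition \ref{prop:approx} applies. We may choose the ample divisor $H$ to be $hL$ plus a divisor supported on the central fibre, for some $h>0$. Then $\cX_\varepsilon$ with
\[\cL_\varepsilon=(1+\varepsilon\alpha h)^{-1}P_\varepsilon\]
is a test configuration for $(X,L)$. The first limit follows from part (1) of Proposition \ref{prop:approx}.

Every exceptional divisor of $\mu\colon\cX_\varepsilon\to\cX$ lies over $Y_0$. So the reduced central fibre of $\cX_\varepsilon$ is at most the pullback of the reduced central fibre of $\cX$, and
\[\Klog_{\cX_\varepsilon}\le\mu^*\Klog_{\cX}+K_{\cX_\varepsilon/\cX}.\]
Intersect this with $P_\varepsilon^n$. The last term tends to zero by part (3) of Proposition \ref{prop:approx}. By part (2), \eqref{eq:Ksharp} and Lemma \ref{lem:volume} with $\Delta=K_Y+E$, the other term on the right tends to the required integral.
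\end{proof}

\section{Semistable local rings}\label{sec:local}

For an isolated singularity, the test configurations just constructed can be made to differ from the product at only one point. Mumford's condition can then take the place of \eqref{eq:M}.

\begin{lem}\label{lem:local}
Let $(X,L)$ be a normal polarised variety and $o\in X$ a semistable point. Let $(\cX,\cL)$ be a test configuration with an equivariant morphism $\rho\colon\cX\to X\times\PP^1$ that is an isomorphism away from $(o,0)$. Write $\cL=L+c\cX_0-\cG$ with $\cG$ exceptional. Then
\[\Klog_{\cX}.\cL^n\ge nc\,\sigma V.\]
\end{lem}

\begin{proof}
Base change preserves the hypotheses and multiplies both sides by its degree. So we may assume that $\cX_0$ is reduced. Since $\cG$ lies over a point,
\[K_{\cX/\PP^1}.\cL^n=nc\,\sigma V+K_{\cX}.(-\cG)^n.\]
We may assume that $\cG\neq0$. The divisor $-\cG$ is $\rho$-ample. So for $k$ large and divisible, the ideal $I_k=\rho_*\cO_{\cX}(-k\cG)$ has multiplicity $-(-k\cG)^{n+1}$, and the higher direct images vanish. The asymptotic Riemann--Roch formula for normal varieties \cite[Thm.\ A.1]{BHJ} shows that the colength of $I_k$ is
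\[\chi(\cO_{X\times\PP^1})-\chi(\cO_{\cX}(-k\cG))=\frac{e(I_k)}{(n+1)!}+\frac{K_{\cX}.(-\cG)^n}{2\,n!}\,k^n+O(k^{n-1}).\]
Hence \eqref{eq:mumford} forces $K_{\cX}.(-\cG)^n\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
After compactifying and resolving elsewhere, we may assume that $o$ is the only singular point of a polarised variety $(X,L)$. As in Section \ref{sec:forms} it is enough to prove statement (1). Suppose it fails, and take $Y$ and $E_0$ from Proposition \ref{prop:pole}, with $\mathfrak g$ vanishing only at $o$.

Let $s>0$ be rational and so small that $L-2sG$ is ample, and put $c=s/r$. Since $c\Gamma\le2sG$, the divisor $L-c\Gamma$ is big and its stable base locus lies over $o$. By Lemma \ref{lem:volume}, the test configurations of Proposition \ref{prop:configurations} satisfy the hypotheses of Lemma \ref{lem:local}. The coefficient of $Y_0$ in $\cL_\varepsilon-L$ tends to $c$, so
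\[\int_0^c(K_Y+E).\langle(L-x\Gamma)^{n-1}\rangle\,dx\ge\sigma Vc.\]
Changing variable and letting $r\to\infty$ as before gives
\[\int_0^s(K_Y+E).\langle(L-xE_0)^{n-1}\rangle\,dx\ge\sigma Vs.\]
For small $s$ this contradicts Proposition \ref{prop:pole}.
\end{proof}

\section{A K-semistable variety with no log canonical boundary}\label{sec:example}

We prove Theorem \ref{thm:example} by finding metrics of almost constant scalar curvature on a resolution. The link with $X$ is that instability passes from a nef class to nearby ample classes, as in the argument of Panov--Ross for surfaces \cite[Sec.\ 3]{PR}.

\begin{lem}\label{lem:resolution}
Let $(X,L)$ be a normal polarised variety that is not K-semistable, let $Y\to X$ be a resolution, and let $H$ be ample on $Y$. Then there is an $\eta>0$ such that for all small rational $t>0$ the pair $(Y,L+tH)$ is not K-semistable, and every K\"ahler metric $\omega\in2\pi c_1(L+tH)$ satisfies
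\[\|S(\omega)-\bar S\|_{L^{4/3}}\ge\eta.\]
Here $S(\omega)$ is the scalar curvature and $\bar S$ is its average.
\end{lem}

\begin{proof}
Take a test configuration with $\DF(\cX,\cL)<0$, and let $\cY$ be the normalised graph of $Y\times\PP^1\dashrightarrow\cX$. Then $(\cY,\cL+tH)$ is a test configuration for $(Y,L+tH)$. By \eqref{eq:DF} and the projection formula, its Donaldson--Futaki invariant tends to $\DF(\cX,\cL)$ as $t\to0$.

Donaldson's inequality \cite[Thm.\ 2]{Don}, for the conjugate exponents $4$ and $4/3$, states that
\[\|S(\omega)-\bar S\|_{L^{4/3}}\cdot N_4\ge-C\,\DF(\cY,\cL+tH).\]
Here $N_4$ is the asymptotic $L^4$-norm of the normalised weights of the test configuration, and $C>0$ depends only on $n$ and, continuously, on the volume. The difference between $\cL+tH$ and the pullback of $L+tH$ is a fixed divisor on $\cY_0$, lying between $-w\cY_0$ and $w\cY_0$ say. So the weights in degree $k$ lie in $[-wk,wk]$, and $N_4$ is bounded as $t\to0$.
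\end{proof}

Combined with Theorem \ref{thm:main} this gives an obstruction on smooth varieties.

\begin{cor}
Let $Y\to X$ be a resolution of a normal polarised variety $(X,L)$ that is not pseudo-lc, and let $H$ be ample on $Y$. Then for small rational $t>0$ the class $c_1(L+tH)$ contains no K\"ahler metric of constant scalar curvature.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $C$ be a curve of genus $g\ge2$ and put $m=n-3\ge1$. Consider the polarised manifolds
\[(B_1,H_1)=\big(C\times\PP^1,\ K_C\boxtimes\cO(1)\big)\quad\text{and}\quad(B_2,H_2)=\big(\PP^m,\cO(6)\big).\]
Let $Y=\PP(H_1\oplus H_2)$ be the $\PP^1$-bundle of quotients over $B_1\times B_2$, and let $L=\cO_Y(1)$, which is semiample. There are disjoint sections $\Sigma_1\in|L-H_2|$ and $\Sigma_2\in|L-H_1|$ with $L|_{\Sigma_i}=H_i$. For $0<\delta<1/2$ the divisor
\[L_\delta=L-\delta(\Sigma_1+\Sigma_2)=(1-2\delta)L+\delta(H_1+H_2)\]
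is ample. Thus $L$ defines a birational morphism $\pi\colon Y\to X$ onto a normal polarised variety $(X,L)$ of dimension $n$, and $\pi$ is an isomorphism away from $\Sigma_1\cup\Sigma_2$.

\medskip\noindent\emph{Step 1: There is no log canonical boundary.}
Suppose that $\Delta$ is effective and $K_X+\Delta$ is $\QQ$-Cartier. Write
\[\pi^*(K_X+\Delta)=K_Y+\Delta_Y+d_1\Sigma_1+d_2\Sigma_2,\]
where $\Delta_Y$ is the proper transform. Let $C'\subset\Sigma_2\simeq C\times\PP^1\times\PP^m$ be a general copy of $C$. It is contracted by $\pi$, and
\[(K_Y+\Sigma_2).C'=2g-2,\qquad\Sigma_2.C'=2-2g,\qquad\Sigma_1.C'=0,\qquad\Delta_Y.C'\ge0.\]
Hence $0\ge(2-d_2)(2g-2)$. So $d_2\ge2$, and $(X,\Delta)$ is not log canonical.

\medskip\noindent\emph{Step 2: $(X,L)$ is K-semistable.}
Normalise the scalar curvature to be the trace of the Ricci form. The standard metrics $\omega_i\in2\pi c_1(H_i)$ then have $S(\omega_1)=-1+2=1$ and $S(\omega_2)=m(m+1)/6$.

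We use the Calabi ansatz in the form given by Hwang--Singer \cite{HS}. Let $\varphi$ be a smooth function on $[\delta,1-\delta]$ that is positive in the interior and vanishes at the two ends, with derivatives $1$ and $-1$ there. It defines a circle invariant K\"ahler metric on $Y$ in the class $2\pi c_1(L_\delta)$, with moment map $x$ and reduced metrics $x\omega_1+(1-x)\omega_2$. The volume form pushes forward to a fixed multiple of $q(x)\,dx$, where $q(x)=x^2(1-x)^m$, and the scalar curvature is
\[S[\varphi]=\frac1x+\frac{m(m+1)}{6(1-x)}-\frac{(q\varphi)''}{q}.\]
For $\varphi_0=x(1-x)/6$ one computes
\[\frac{(q\varphi_0)''}{q}=\frac1x+\frac{m(m+1)}{6(1-x)}-\frac{(m+3)(m+4)}6,\]
so $S[\varphi_0]$ is the constant $n(n+1)/6$.

To meet the boundary conditions, fix a smooth function $\chi$ on $[1,\infty)$ with $\chi(1)=0$ and $\chi'(1)=6$ that is positive on $(1,\infty)$ and equal to $1$ on $[2,\infty)$. For $\delta<1/4$ the function
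\[\varphi_\delta(x)=\frac{\varphi_0(x)}{1-\delta}\,\chi\Big(\frac x\delta\Big)\chi\Big(\frac{1-x}\delta\Big)\]
defines a K\"ahler metric $\omega_\delta\in2\pi c_1(L_\delta)$. As $\delta\to0$ we have $S[\varphi_\delta]\to n(n+1)/6$ pointwise on $(0,1)$. Also $x(1-x)|S[\varphi_\delta]|$ is bounded independently of $\delta$, because the $j$th derivative of $\varphi_\delta$ is $O\big((x(1-x))^{1-j}\big)$ for $j=0,1,2$. As $m\ge1$, the function $(x(1-x))^{-4/3}q(x)$ is integrable on $(0,1)$. By dominated convergence,
\[\|S(\omega_\delta)-\bar S\|_{L^{4/3}}\to0.\]
But $L_\delta=(1-4\delta)(L+tL_{1/4})$ with $t=4\delta/(1-4\delta)$. So Lemma \ref{lem:resolution}, applied with $H=L_{1/4}$, shows that $(X,L)$ is K-semistable.
\end{proof}

\end{document}
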